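\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}\newcommand{\cM}{\mathcal M}
\newcommand{\x}{\mathbf x}\newcommand{\bu}{\mathbf u}\newcommand{\bh}{\mathbf h}
\newcommand{\bd}{\mathbf d}\newcommand{\be}{\mathbf e}\newcommand{\bn}{\mathbf n}
\newcommand{\br}{\mathbf r}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}\newcommand{\fe}{\mathfrak e}\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}\newcommand{\fr}{\mathfrak r}\newcommand{\fm}{\mathfrak m}
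\newcommand{\ve}{\varepsilon}\newcommand{\su}{\langle\mathbf u\rangle}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\dens}{dens}

\begin{document}
\title[The divisor problem of any order for binary forms]
{The divisor problem of any order for binary forms with one quadratic factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $m\ge2$ we estimate, with a power saving, the sum of the $m$-fold divisor function over the values of a quartic form $L_1L_2Q$. For the forms $L_1\cdots L_kQ$ of any degree we obtain the first $m$ terms of the expansion.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $k\ge2$, let $L_1,\dots,L_k\in\Z[\x]$ be linear forms in $\x=(x_1,x_2)$, and let $Q\in\Z[\x]$ be a quadratic form. Put $F=L_1\cdots L_kQ$. Given a region $\cR\subset\R^2$ and an arithmetic function $g$, we study
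$$T_g(X)=\sum_{\x\in\Z^2\cap X\cR}g(F(\x))$$
under the following hypotheses.
\begin{enumerate}
\item[(H1)] $\cR$ is open, bounded and convex.
\item[(H2)] No two of the $L_i$ are proportional, and $Q$ is irreducible over $\Q$.
\item[(H3)] The $L_i$ and $Q$ are positive on $\cR$.
\item[(H4)] $g$ is multiplicative, and there are an integer $m\ge2$ and a constant $B$ such that $g(p)=m$ and $|g(p^\nu)|\le(\nu+1)^B$ for all primes $p$ and all $\nu\ge1$.
\end{enumerate}
The main examples are the $m$-fold divisor function $\tau_m$ and the powers $\tau^j$ of $\tau=\tau_2$. We set $r=(k+1)(m-1)$ and, taking the primes in increasing order,
\begin{equation}\label{const}
C_g=\frac{2^{m-1}}{(m-1)!^{\,k+1}}\prod_p\Big(1-\frac1p\Big)^{r}\int_{\Z_p^2}g\big(p^{v_p(F(\x))}\big)\,d\x .
\end{equation}
Our main theorem concerns the quartic case.

\begin{thm}\label{t1}
Assume \textup{(H1)--(H4)} and $k=2$. There are $\delta>0$ and a polynomial $P$ of degree at most $r=3(m-1)$ such that, for $X\ge2$,
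$$T_g(X)=X^2P(\log X)+O(X^{2-\delta}).$$
The coefficient of degree $r$ in $P$ is $C_g\vol(\cR)$.
\end{thm}

In higher degree we save almost $m$ powers of the logarithm.

\begin{thm}\label{t2}
Assume \textup{(H1)--(H4)}, with any $k\ge2$. There is a polynomial $P$ of degree at most $r$, whose coefficient of degree $r$ is $C_g\vol(\cR)$, such that for $\ve>0$ and $X\ge2$,
$$T_g(X)=X^2P(\log X)+O\big(X^2(\log X)^{r-m+\ve}\big).$$
\end{thm}

For $k=2$ and $g=\tau$, de la Bret\`eche and Browning \cite[Th\'eor\`eme 1]{BB} found the leading term, with error $O(X^2(\log X)^{2+\ve})$. Their method develops that of Daniel \cite{D} for irreducible quartics. It counts points in lattices of index up to about $X^2$, whereas a direct treatment of $\tau_m(L_1L_2Q)$ would require index $X^{4-4/m}$. Leung and Pandey \cite{LP} recently obtained a power saving for $\tau(x_1^4+x_2^4)$. Theorem \ref{t1} gives a power saving in the problem of \cite{BB}, and does so for all the higher divisor functions and all the moments of $\tau$ at once.

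Products of linear forms were treated by Matthiesen \cite{M}. Forms with one further quadratic factor occur in the work of Frantzikinakis and Host \cite{FH} on bounded multiplicative functions, and in the work of Green and Sawhney \cite{GS} and Achenjang and Woo \cite{AW} on primes.

One expects a power saving for every $k$. We do not prove this, because Theorem \ref{t4} below is restricted to two linear forms; every other step works for all $k$. We also make no attempt to compute $\delta$, which is very small.

\section{Method and other results}

Write $\cL=\log X$, $e(t)=e^{2\pi it}$ and $[N]=\Z\cap[1,N]$. The letters $c,\delta$ and $C$ denote small and large positive constants, which depend on the fixed data and may change from line to line. Estimates containing $\ve$ hold for every $\ve>0$, and $X$ is taken large. For $f:\Z\to\mathbb C$ of finite support, $\bh\in\Z^s$, and $\cC$ complex conjugation, put $\hat f(\xi)=\sum_nf(n)e(-n\xi)$ and
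$$\Delta_\bh f(n)=\prod_{\omega\in\{0,1\}^s}\cC^{|\omega|}f(n+\omega\cdot\bh),\qquad
U_s(f;N)=N^{-s-1}\sum_{n,\bh}\Delta_\bh f(n).$$
For $s\ge2$, the Gowers norm $U_s^{1/2^s}$ satisfies the triangle inequality and is unchanged when $f(n)$ is multiplied by $e(\xi n)$.

Let $K$ be the splitting field of $Q$, let $\cO$ be its ring of integers, and let $K_\infty=K\otimes\R$, with a Euclidean norm $|\cdot|$. We use $\tau_m$ also for the divisor function on nonzero ideals of $\cO$. Arithmetic functions are taken to be zero at non-integral arguments.

Fix pairwise non-proportional linear forms $\ell_1,\dots,\ell_k:\cO\to\Z$. We call
$$w(z)=f_1(\ell_1(z))\cdots f_k(\ell_k(z))$$
\emph{admissible} if each $f_i$ is supported in $[CX]$ with $f_i\ll\tau^C$, and if one of the $f_i$ satisfies $U_s(f_i;X)\ll_sX^{-c_s}$ for every $s\ge2$, where $c_s>0$. Estimates for admissible weights depend on $w$ only through these constants.

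\begin{thm}\label{t3}
If $k=2$ and $w$ is admissible, then uniformly in the ideal $\fc$,
$$\sum_{z\in\cO}w(z)\tau_m(z\fc^{-1})\ll X^{2-\delta}.$$
\end{thm}

To localise the divisors, fix a smooth $\phi\ge0$ supported in $[0,1]$, with integral $1$. For $\bu\in\R^j$ put $\su=u_1+\dots+u_j$ and, over $\Q$ or $K$,
\begin{equation}\label{Du}
D_\bu(\fn)=\sum_{\fn_1\cdots\fn_j=\fn}\ \prod_{i=1}^j\phi(\log N\fn_i-u_i),
\qquad\text{so that}\qquad \tau_m=\int_{[-1,\infty)^m}D_\bu\,d\bu .
\end{equation}
Bilinear methods deal with a factor $\fn_i$ of norm between $X^{\eta'}$ and $X^{1-\eta}$. They fail when $z$ splits into two factors of norm close to $X$. Green and Sawhney meet the same obstacle, and remark in \cite[\S1.2]{GS} that an estimate at this level seems difficult even for smooth coefficients. The next result removes it, by letting us slide the factorisation away from the centre.

\begin{thm}\label{t4}
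There are $\eta\in(0,\frac14)$ and $\delta>0$, depending only on $K$, with the following property. Let $\bu,\bu'\in\R^2$ have the same sum, and let all four coordinates be at least $(1-\eta)\cL$. Then for every ideal $\fc$ and all functions $f_1,f_2$ supported in $[CX]$,
$$\sum_{z\in\cO}f_1(\ell_1(z))f_2(\ell_2(z))\,(D_\bu-D_{\bu'})(z\fc^{-1})\ll X^{1-\delta}\|f_1\|_2\|f_2\|_2 .$$
\end{thm}

Both weights are arbitrary here. For quadric surfaces with one arbitrary weight, see Guria, Sharma and Singh \cite{GSS}.

In Section \ref{s3} we bound Gowers norms of truncated divisor sums, using degree lowering in the spirit of Peluse and Prendiville \cite{PP}. Section \ref{s4} applies this to a smooth version of the approximant to $\tau_m$ introduced by Matom\"aki, Shao, Tao and Ter\"av\"ainen \cite{MSTT}. Section \ref{s5} treats bilinear sums by the strategy of \cite{FH,GS}, with the concatenation argument of Kravitz, Kuca and Leng \cite{KKL}. Theorem \ref{t4} is proved in Section \ref{s6}, from mixing on a quotient of $\mathrm{SL}_2(K_\infty)$; the combination of mixing with the Cauchy--Schwarz inequality follows Venkatesh \cite{V}. The last two sections deduce the other theorems.

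We shall often use two simple facts. First, an ideal has $O(\cL)$ generators with $|z|\ll X$. So by H\"older's inequality any fixed product of powers of $\tau(z\cO)$ and of the $\tau(|\ell_i(z)|)$ has sum $O(X^2\cL^C)$ over $|z|\ll X$, zero arguments being omitted. Second, let $t_1,\dots,t_s$ be independent random variables, and suppose that $|b_j|\le1$ and that $b_j$ does not depend on $t_j$. Then $s$ applications of Cauchy--Schwarz give the box inequality
\begin{equation}\label{box}
\Big|\E\,G(\mathbf t)\prod_{j=1}^sb_j(\mathbf t)\Big|^{2^s}\le\E\prod_{\omega\in\{0,1\}^s}\cC^{|\omega|}G(t_1^{\omega_1},\dots,t_s^{\omega_s}),
\end{equation}
where $t_j^0,t_j^1$ are independent copies of $t_j$.

\section{Gowers norms of truncated divisor sums}\label{s3}

For $G$ supported in $[N]$ define
$$\cD_sG(n)=N^{-s}\sum_{\bh\in\Z^s}\prod_{\omega\ne0}\cC^{|\omega|}G(n+\omega\cdot\bh).$$

\begin{lem}\label{restrict}
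Let $s\ge2$ and $|G|\le1$. If $\varphi$ is supported in $[M]$ and $dM\le2N$, then
$$\Big|\frac1M\sum_n\varphi(n)\cD_sG(dn)\Big|^{2^s}\ll U_s(\varphi;M).$$
\end{lem}

\begin{proof}
Replace $n$ by $n+t_1+\dots+t_s$ and $h_j$ by $h_j-dt_j$, and average over $t_j\in[M]$. Only $n\ll M$ and $\bh\ll N$ contribute; fix these. The factor indexed by $\omega$ is now independent of $t_j$ whenever $\omega_j=1$. Regard the $t_j$ as residues modulo $\lceil10sM\rceil$, and include the conditions $t_j\in[M]$ among the bounded factors, which is possible as $s\ge2$. Then \eqref{box} gives the result.
\end{proof}

\begin{lem}\label{typeI}
Let $s\ge2$ and $\sigma>0$. Let $f(n)=\sum_{d\mid n}a_d$, where $a_d\ll N^\ve$, $a_d=0$ for $d>N^{1-\sigma}$, and
$$\sum_{q\mid d}\frac{a_d}d\ll N^{-\sigma}\qquad\text{uniformly for }q\ge1.$$
Then $U_s(f1_{[N]};N)\ll N^{-c}$ for some $c=c(s,\sigma)>0$.
\end{lem}

\begin{proof}
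Put $G=f1_{[N]}$. Write $\xi=b/q+\lambda$ with $(b,q)=1$, $q\le N^{1-\sigma/2}$ and $|\lambda|\le N^{\sigma/2-1}/q$. If $q\nmid d$ and $d\le N^{1-\sigma}$, then $\|d\xi\|\ge\frac12\|db/q\|$. These $d$ therefore contribute $O(N^{1-\sigma/2+\ve})$ to $\hat G(\xi)$. For $q\mid d$ we use
$$\sum_{l\le N/d}e(-dl\lambda)=\frac1d\int_0^Ne(-\lambda t)\,dt+O(N^{\sigma/2}).$$
Hence $\hat G(\xi)\ll N^{1-\sigma/2+\ve}$, which proves the case $s=2$.

We now pass from $s$ to $s+1$. Let $Z=N^\theta$ with $0<\theta<\sigma/2$. Let $\cP$ be the set of primes in $(Z,2Z]$, and let $\E_p$ be the average over $\cP$. Put $M=N/Z$ and $\beta=f1_{[M]}$. We claim that
\begin{equation}\label{lower}
U_{s+1}(G;N)\ll N^\ve\big(Z^{-1}+Z^CN^{-\sigma}+Z^CU_s(\beta;M)\big)^c,
\end{equation}
with $c,C$ depending only on $s$. The inductive hypothesis applies to $\beta$ with $\sigma/2$ in place of $\sigma$. So \eqref{lower} completes the proof when $\theta$ is small enough.

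\emph{Inserting a prime.} Let $\nu(l)=\E_p\,p1_{p\mid l}$. For $N'\ge N^\sigma$ we have
\begin{equation}\label{nu}
U_{s+1}\big((\nu-1)1_{[N']};N'\big)\ll N^\ve Z^{-1}+Z^CN^{-\sigma}.
\end{equation}
To see this, expand the left side, with one prime $p_\omega$ at each vertex. Up to the second term in \eqref{nu}, we may replace $\prod_\omega(p_\omega1_{p_\omega\mid n+\omega\cdot\bh}-1)$ by its mean over residue classes. This mean factors over the distinct primes. A prime occurring once gives $0$. A prime $p$ occurring $j\ge2$ times gives at most $4p^{j-2}$ in modulus, since any two of the forms are independent modulo $p$. There are $O(Z^i)$ tuples with exactly $i$ distinct primes, so they contribute $O(N^\ve Z^{-i})$. This proves \eqref{nu}.

Now $U_{s+1}(G;N)=N^{-1}\sum_da_d\sum_{l\le N/d}\cD_{s+1}G(dl)$. By Lemma \ref{restrict} and \eqref{nu}, inserting $\nu(l)$ causes an error acceptable in \eqref{lower}. The expression becomes
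$$\E_p\frac pN\sum_{n\le N/p}\beta(n)\cD_{s+1}G(pn).$$
Remove the condition $n\le N/p$ by Fourier inversion, at the cost of a logarithm and a linear phase. Next use the identity
$$\cD_{s+1}G(x)=\frac1N\sum_y\overline{G(x+y)}\,\cD_s(\Delta_yG)(x),$$
and apply Lemma \ref{restrict} for each $y\ll N$. By H\"older's inequality our expression is $O(N^\ve\Sigma^{1/2^s})$, where
$$\Sigma=\E_p\frac1N\sum_yU_s\big(\beta\,\overline{G(p\,\cdot+y)};M\big).$$
Expand $\Sigma$, call the last difference $\mu$, and apply Parseval's identity to the sum involving $\beta$. This gives
\begin{equation}\label{Sigma}
\Sigma=M^{-s}\sum_{\bh\in\Z^{s-1}}\int_0^1|\widehat{\Delta_\bh\beta}(\xi)|^2J_\bh(\xi)\,d\xi,
\end{equation}
where
$$J_\bh(\xi)=\E_p\frac1N\sum_x\overline{\Delta_{p\bh}G(x)}B_p(x),\qquad
B_p(x)=\frac1M\sum_{\mu\in\Z}e(-\mu\xi)\Delta_{p\bh}G(x+p\mu).$$
Both $B_p$ and $J_\bh$ are $O(N^\ve)$, and
\begin{equation}\label{eigen}
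B_p(x+p)=e(\xi)B_p(x).
\end{equation}

\emph{Major arcs.} Put $l=2^{s-1}$ and $C_1=2^l+1$. Let $\mathfrak M$ be the set of $\xi\in[0,1]$ with $\|q\xi\|\le Z^{2C_1}/N$ for some $1\le q\le Z^{C_1}$. It has measure $O(Z^{3C_1}/N)$. Since $\sum_{\bh,n}\Delta_\bh\Delta_\mu\beta(n)\ge0$ for each $\mu$, we have
$$\sum_\bh|\widehat{\Delta_\bh\beta}(\xi)|^2\le M^{s+1}U_s(\beta;M).$$
So $\mathfrak M$ contributes $O(N^\ve Z^{3C_1}U_s(\beta;M))$ to \eqref{Sigma}.

\emph{Minor arcs.} By Parseval's identity, it remains to show that $J_\bh(\xi)\ll N^\ve Z^{-c}$ for $\xi\notin\mathfrak M$ and $\bh\ll M$. Set $B_t=0$ for $t\notin\cP$. Then
$$J_\bh(\xi)=\frac1{N\#\cP}\sum_{t,x}B_t(x)\prod_{j=1}^lG_j(x+c_jt),$$
with $G_j\in\{G,\overline G\}$ and integers $c_j\ll M$. Replace $(t,x)$ by $(t+\sum v_j,\,x-\sum c_jv_j)$ and average over $v_j\in[Z]$. The $j$th factor is then independent of $v_j$, and we may confine $t$ and $x$ to intervals of lengths $\asymp Z$ and $\asymp N$. By \eqref{box},
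$$|J_\bh(\xi)|^{2^l}\ll N^\ve\,\E_{t,\mathbf v^0,\mathbf v^1}\Big|\E_x\prod_{\omega\in\{0,1\}^l}\cC^{|\omega|}B_{t_\omega}\Big(x-\sum_jc_jv_j^{\omega_j}\Big)\Big|,\qquad t_\omega=t+\sum_jv_j^{\omega_j}.$$
The $t_\omega$ are distinct outside an event of probability $O(1/Z)$, and we may assume that they all lie in $\cP$. Put $T=\prod t_\omega$ and $q=\sum(-1)^{|\omega|}T/t_\omega$. Then $t_{\mathbf0}\nmid q$, so $0<|q|\le Z^{C_1}$. By \eqref{eigen}, the shift $x\mapsto x+T$ multiplies the product by $e(q\xi)$. Its average over $x$ is therefore
$$\ll N^\ve\frac{T}{N\|q\xi\|}\ll\frac{N^\ve}Z.$$
This proves \eqref{lower}.
\end{proof}

\section{Properties of the functions $D_\bu$ and $\tau_{m,\rho}$}\label{s4}

In this section $\rho\asymp\cL$ and $12m\rho\le\cL$. Over $\Q$ or $K$, define
\begin{equation}\label{model}
\tau_{m,\rho}=\sum_{j=1}^m\binom mj\int_{\Omega_j}\frac{(u_1+\dots+u_j-j\rho)^{j-1}}{(j-1)!\,\rho^{j-1}}D_\bu\,d\bu,
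\end{equation}
where $\Omega_j$ is given by $u_1>\rho$, by $\rho<u_2,\dots,u_j\le2\rho$, and by $-1\le u_{j+1},\dots,u_m\le\rho$. Clearly
\begin{equation}\label{major}
0\le\tau_{m,\rho}(\fn)\ll\tau_m(\fn)\qquad(\log N\fn\ll\cL).
\end{equation}

Write $\bu\sim\bu'$ if $\su=\langle\bu'\rangle$ and, for each $i$, either $u_i=u_i'$ or both exceed $\rho$. Sort the integral \eqref{Du} by the number $j$ of coordinates exceeding $\rho$; by symmetry these may be taken to be the first $j$. Fix the other coordinates and $U=u_1+\dots+u_j$. The resulting slice has mass $(U-j\rho)^{j-1}/(j-1)!$. If $\su\ge2m\rho$, the corresponding slice of \eqref{model} has the same mass. Hence:
\begin{itemize}
\item[$(*)$] The contribution to $\tau_m-\tau_{m,\rho}$ from $\su$ in a subinterval of $[2m\rho,3\cL]$ is a superposition, of total mass $O(\cL^m)$, of differences $D_\bu-D_{\bu'}$ with $\bu\sim\bu'$.
\end{itemize}

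Let $\kappa_0$ be the residue at $1$ of the zeta function of the field, and put
$$\pi(\fr)=\prod_{\fp\mid\fr}\Big(1-\frac1{N\fp}\Big)^{m-1}\sum_{\nu\ge v_\fp(\fr)}\frac{\tau_{m-1}(\fp^\nu)}{N\fp^\nu}.$$

\begin{lem}\label{poly}
There are polynomials $P_{\fd,\rho}$ of degree at most $m-1$, equal to zero for $N\fd>e^{2m\rho}$, such that
$$\tau_{m,\rho}(\fn)=\sum_{\fd\mid\fn}P_{\fd,\rho}(\log N\fn)\qquad(\log N\fn\ge3m\rho).$$
For $3m\rho\le t\ll\rho$, both $P_{\fd,\rho}(t)$ and its derivative are $O(\tau_{m-1}(\fd))$. In the same range, for fixed $\fr$ and $\rho\to\infty$,
$$\sum_{\fr\mid\fd}\frac{P_{\fd,\rho}(t)}{N\fd}=(\pi(\fr)+o(1))\frac{(\kappa_0t)^{m-1}}{(m-1)!}.$$
\end{lem}

\begin{proof}
Put $\fd=\fn_2\cdots\fn_m$, $t=\log N\fn$ and $u_1=t-\log N\fd-v$, where $v\in[0,1]$ has weight $\phi(v)$. The condition $u_1>\rho$ is automatic. This gives the polynomials and their bounds.

The sum $\sum_{\fr\mid\fd}D_{(u_2,\dots,u_m)}(\fd)/N\fd$ is bounded. It tends to $\kappa_0^{m-1}\pi(\fr)$ as $\min u_i\to\infty$, as one sees by counting the ideals $\fn_i$ with prescribed $(\fn_i,\fr)$. The bracket in \eqref{model} equals $t-u_{j+1}-\dots-u_m-j\rho+O(1)$. Finally,
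$$\sum_{j=1}^m\binom mj\int_{[0,\rho]^{m-j}}\frac{(t-u_{j+1}-\dots-u_m-j\rho)^{j-1}}{(j-1)!}\,du_{j+1}\cdots du_m=\frac{t^{m-1}}{(m-1)!},$$
since both sides measure the simplex $\{u_i\ge0,\ \su=t\}$.
\end{proof}

\begin{lem}\label{uniform}
Over $\Q$, for $s\ge2$ and $X'\ll X$, we have $U_s((\tau_m-\tau_{m,\rho})1_{[X']};X)\ll X^{-c}$, with $c>0$ depending on $s$.
\end{lem}

\begin{proof}
The range $\su<\cL/2$ gives a function supported on $n\ll X^{1/2}$, which is negligible. Removing the cutoff $1_{[X']}$ costs a logarithm. So by $(*)$ it suffices to treat $D_\bu-D_{\bu'}$, where $\bu\sim\bu'$ and $N=e^{m+\su}$ satisfies $X^{1/2}\le N\ll X$.

Let $d$ be the product of all the variables except the one with largest $u_i$. This gives $D_\bu(n)=\sum_{d\mid n}a_d(\log n)$ with $d\ll N^{1-1/m}$. The function $a_d$ is smooth and supported in $[\log N-m,\log N]$, and its derivatives are $O(N^\ve)$. Order the coordinates so that $u_1,\dots,u_j$ are those exceeding $\rho$, and let $U$ be their sum. Split the $j-1$ large variables in $d$ into classes modulo $q\le e^{\rho/2}$, and replace the sums by integrals. We get
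$$\sum_{q\mid d}\frac{a_d(t)}d=\sum_{n'}\frac{D_{(u_{j+1},\dots,u_m)}(n')}{n'}\,\varpi_q(n')\,\phi^{*j}(t-\log n'-U)+O(qe^{-\rho}),$$
where $\varpi_q(n')$ is the proportion of $(b_2,\dots,b_j)$ modulo $q$ with $q\mid n'b_2\cdots b_j$. The main term is the same for $\bu'$. The difference $b_d=a_d-a_d'$ of the two sets of coefficients therefore satisfies
$$\sum_{q\mid d}\frac{b_d(t)}d\ll N^\ve e^{-\rho/2}.$$
For $q>e^{\rho/2}$ this bound is trivial.

Take $\psi\in C_c^\infty(0,2)$ equal to $1$ on $[e^{-m},1]$. For $n\le N$, Fourier inversion on $\R$ gives
$$(D_\bu-D_{\bu'})(n)=\int_\R\psi(n/N)e(y\log n)\sum_{d\mid n}\hat b_d(y)\,dy .$$
The range $|y|>e^{\rho/20}$ is negligible. The factor $\psi(n/N)e(y\log n)$ is a superposition of linear phases of total mass $O((1+|y|)^2)$. We conclude by applying Lemma \ref{typeI} to the coefficients $(1+|y|)^4\hat b_d(y)$.
\end{proof}

Over $K$ we need to pass from ideals to elements. Fix integral representatives $\fa$ of the ideal classes. Fix a smooth function $\vartheta$ on $K_\infty^\times$, invariant under positive real scalars and supported where $|y|^2\asymp|Ny|$, such that $\sum_{\epsilon\in\cO^\times}\vartheta(\epsilon y)=1$. The function
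$$V_\fa(y)=\vartheta(y)\,\phi\big(\log(|Ny|/N\fa)\big)$$
lies in $C_c^\infty(K_\infty^\times)$. Writing $\fa_i\fn_i=(\alpha_i)$, we find for $\bu\in\R^j$ and any $\Psi$ supported on $0<|z|\ll X$ that
\begin{equation}\label{param}
\sum_{z\in\cO}\Psi(z)D_\bu(z\fc^{-1})=\sum_{\fa_1,\dots,\fa_j}\sum_\lambda\sum_{\alpha_i\in\fa_i}\Psi(\lambda\alpha_1\cdots\alpha_j)\prod_{i=1}^jV_{\fa_i}(e^{-u_i/2}\alpha_i).
\end{equation}
Here $\lambda$ runs over the generators, if any, of $\fc(\fa_1\cdots\fa_j)^{-1}$. Only those with $|\lambda|\ll Xe^{-\su/2}$ contribute. As $|N\lambda|\gg1$, there are $O(\cL)$ of them, and there are none unless $e^{\su}\ll X^2$.

\begin{lem}\label{Kmodel}
Let $\psi$ be supported in a fixed ball of $K_\infty$, with supremum and Lipschitz constant at most $\Theta$. Let $\Lambda$ be a lattice with $q\cO\subseteq\Lambda\subseteq\cO$. Then, uniformly in $\fc$,
$$\sum_{0\ne z\in\Lambda}\psi(z/X)(\tau_m-\tau_{m,\rho})(z\fc^{-1})\ll q\Theta e^{-\rho/2}X^{2+\ve}.$$
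\end{lem}

\begin{proof}
We may assume $q\le e^{\rho/2}$. The range $\su<2m\rho$ involves $O(e^{2m\rho}\cL)$ values of $z$ and is negligible. By $(*)$ it suffices to compare \eqref{param} for $\bu\sim\bu'$. Fix the $\fa_i$, $\lambda$, and those $\alpha_i$ with $u_i\le\rho$. Membership of $\Lambda$ depends only on the classes of the other $\alpha_i$ modulo $q\fa_i$. In each class replace the sum by an integral over the variables $y_i=e^{-u_i/2}\alpha_i$. The summand has Lipschitz constant $O(\Theta)$ in these variables, and the mesh is $O(qe^{-\rho/2})$, so the total error is acceptable. The integral depends on the large $u_i$ only through their sum, so it cancels in the difference.
\end{proof}

\section{Bilinear sums}\label{s5}

For probability measures $\mu_1,\dots,\mu_s$ on $\Z$, which we call slots, put
$$\square(f;\mu_1,\dots,\mu_s)=\frac1X\,\E\sum_n\Delta_{\mathbf t^1-\mathbf t^0}f(n)\ge0,$$
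where the $t_j^0,t_j^1$ are independent with law $\mu_j$. Write $\check\mu(n)=\mu(-n)$. The next lemma is a form of the concatenation theorem of \cite{KKL}.

\begin{lem}\label{concat}
Let $\iota$ be a random index and $\eta>0$. Let $|f|\le1$, and let $f$ and the measures $\mu_{j,\iota}$ be supported in $[-CX,CX]$. Suppose that each $\bar\mu_j=\E_\iota\,\mu_{j,\iota}*\check\mu_{j,\iota}$ satisfies $\bar\mu_j(0)\ll X^{-\eta}$ and $\bar\mu_j(n)\ll X^{\ve-1}$ for $n\ne0$. Then
$$\E_\iota\square(f;\mu_{1,\iota},\dots,\mu_{s,\iota})\ll X^\ve U_{s'}(f;X)^c,$$
where $s'\ge2$ and $c>0$ depend only on $s$ and $\eta$.
\end{lem}

\begin{proof}
Let $\iota'$ be an independent copy of $\iota$. Using only the support conditions, we first show that
\begin{equation}\label{step}
\big(\E_\iota\square(f;(\mu_{j,\iota})_j)\big)^C\ll\E_{\iota,\iota'}\square\big(f;\mu_{1,\iota}*\mu_{1,\iota'},(\mu_{j,\iota})_{j\ge2},(\mu_{j,\iota'})_{j\ge2}\big).
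\end{equation}
Remove the factor $f(n)$ by Cauchy--Schwarz in $n$. This duplicates $\iota$ and $\bh=\mathbf t^1-\mathbf t^0$. Fix $\iota,\iota',h_1,h_1'$, and translate $n$ by $\sum_{j\ge2}(t_j^0+t_j'^{\,0})$. Apart from the translate of $\overline{f(n+h_1)}f(n+h_1')$, every factor is now independent of one of these $2s-2$ variables. Apply \eqref{box} in these variables, and average using H\"older's inequality. Since $h_1-h_1'$ is the difference of two independent samples of $\mu_{1,\iota}*\mu_{1,\iota'}$, we get \eqref{step}. When $s=1$ the first step alone suffices. Further slots that do not depend on $\iota$ can be carried along without duplication, by applying \eqref{step} to the corresponding differences of $f$.

Call a slot simple if it is some $\mu_{j,\iota}$, and double if it is some $\mu_{j,\iota}*\mu_{j,\iota'}$ with independent indices. Take an index that occurs in $a\ge1$ simple slots, condition on all other indices, and apply \eqref{step} with one of these slots first. That index is replaced by two indices, each occurring in $a-1$ simple slots. Double slots stay double, and the other simple slots are unchanged. So after boundedly many steps all slots are double.

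Now regard the tuple of all indices as one index, and repeat. Eventually each of the $s''$ slots is a convolution $\nu$ of $l\ge1/\eta$ independent copies of some $\mu_{j,\iota}$. Then
$$\E\max_n(\nu*\check\nu)(n)=\bar\mu_j^{*l}(0)\le\bar\mu_j(0)^l+l\max_{n\ne0}\bar\mu_j(n)\ll X^{\ve-1}.$$
Outside an event of probability $O(X^\ve/\Theta)$, every slot therefore satisfies $\nu*\check\nu\le\Theta/X$. In that case
$$\square\le\Theta^{s''}X^{-s''-1}\sum_{\bh\in\Z^{s''}}\Big|\sum_n\Delta_\bh f(n)\Big|\ll\Theta^{s''}U_{s''+1}(f;X)^{1/2}.$$
As $\square\ll1$ always, it remains to optimise $\Theta$.
\end{proof}

\begin{lem}\label{typeII}
Let $k\ge2$, $\eta>0$ and $1\le A\le X^{1-\eta}$, and let $w$ be admissible. Let $a,b\ll\tau^C$ be functions on ideals, with $a$ supported on $A\le N\fd\le3A$. Then, for some $\delta=\delta(\eta)>0$,
$$\sum_zw(z)\sum_{\fd\fn=(z)}a(\fd)b(\fn)\ll X^2\cL^CA^{-1/5}+X^{2-\delta}.$$
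\end{lem}

\begin{proof}
Say that $f_1$ has small Gowers norms. Restrict $\fd$ to one ideal class, and choose $\alpha$ with $(\alpha)=\fa\fd$ and $|\alpha|^2\asymp|N\alpha|\asymp A$. Then $z=\alpha\beta$ and $\fn=\beta\fa$, where $\beta\in\fa^{-1}$ and $|\beta|\ll XA^{-1/2}$. By Cauchy--Schwarz in $\beta$, the square of the sum is
\begin{equation}\label{CS}
\ll X^2\cL^CA^{\ve-1}\sum_{\alpha,\alpha'}|\Sigma(\alpha,\alpha')|,\qquad\Sigma(\alpha,\alpha')=\sum_\beta w(\alpha\beta)\overline{w(\alpha'\beta)}.
\end{equation}
Call $(\alpha,\alpha')$ degenerate if $\ell_1(\alpha\,\cdot)$ is proportional to some $\ell_j(\alpha'\cdot)$. This puts $\alpha'/\alpha$ on one of $k$ fixed rational lines, so each element lies in $O(A^{1/2})$ degenerate pairs. Since $\sum_{\alpha,\beta}|w(\alpha\beta)|^2\ll X^2\cL^C$, these pairs contribute $O(X^4\cL^CA^{\ve-1/2})$ to \eqref{CS}.

For the other pairs, fix nonzero $v_j\in\cO$ with $\ell_j(v_j)=0$, and let a bar denote conjugation in $K$. Consider the $s=2k-1$ elements $\gamma$ given by
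$$\bar\alpha v_j\quad(2\le j\le k),\qquad\bar\alpha'v_j\quad(1\le j\le k).$$
Translate $\beta$ by $\sum t_\gamma\gamma$ and average over $t_\gamma\in[X/A]$. Each factor other than $f_1(\ell_1(\alpha\beta))$ is independent of some $t_\gamma$. The integers $n_\gamma=\ell_1(\alpha\gamma)$ are nonzero and $O(A)$. Let $\mu_\gamma$ be uniform on $n_\gamma\cdot[X/A]$, and let $c(\alpha)$ be the largest rational integer dividing $\alpha$. On $|\beta|\ll XA^{-1/2}$ the map $\beta\mapsto\ell_1(\alpha\beta)$ has fibres of size $O(c(\alpha)X/A)$. So \eqref{box} and H\"older's inequality give
\begin{equation}\label{offdiag}
\Sigma(\alpha,\alpha')\ll X^{2+\ve}A^{-1}\big(c(\alpha)\,\square(f_1;(\mu_\gamma))\big)^{1/2^s}.
\end{equation}

By positivity we may average the right side over all non-degenerate pairs $\iota=(\alpha,\alpha')$ of nonzero elements of $\cO$ of size at most $CA^{1/2}$. There are $\asymp A^2$ of these, and $\E_\iota c(\alpha)\ll\cL$. Each $n_\gamma$ takes a given value for $O(AX^\ve)$ pairs. For $n_\gamma=\ell_1(v_j)N\alpha$ this follows from the divisor bound. For $n_\gamma=\ell_1(\alpha\bar\alpha'v_j)$, each $\alpha$ admits $O(c(\alpha)A^{1/2}/|\alpha|)$ values of $\alpha'$, and we sum over $\alpha$.

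It follows that $\bar\mu_\gamma(n)\ll X^{\ve-1}$ for $n\ne0$, while $\bar\mu_\gamma(0)\ll A/X$. Lemma \ref{concat}, applied to $f_1/\max(1,\|f_1\|_\infty)$, gives $\E_\iota\square(f_1;(\mu_\gamma))\ll X^{-c}$. By \eqref{offdiag} and H\"older's inequality, the non-degenerate pairs contribute $O(X^{4-2\delta})$ to \eqref{CS}.
\end{proof}

\section{Proof of Theorem \ref{t4}}\label{s6}

\subsection{Passage to an automorphic function}
Apply \eqref{param} with $j=2$, and fix $\fa=\fa_1$, $\fb=\fa_2$ and $\lambda$. Put $A=e^{\su/4}$, $T=e^{(u_1-u_2)/4}$ and $T'=e^{(u_1'-u_2')/4}$. We may assume that
$$X^{1-\eta}\le A^2\ll X,\qquad 1\ll|\lambda|\ll X^\eta,\qquad X^{-\eta}\ll T,T'\ll X^\eta.$$
With $W(\alpha,\beta)=V_\fa(\alpha/T)V_\fb(T\beta)-V_\fa(\alpha/T')V_\fb(T'\beta)$, we must bound
$$S=\sum_{\alpha\in\fa,\,\beta\in\fb}W(\alpha/A,\beta/A)f_1(\ell_1(\lambda\alpha\beta))f_2(\ell_2(\lambda\alpha\beta)).$$
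The reason for taking a difference is that, by a change of variables,
\begin{equation}\label{zero}
\iint_{K_\infty^2}W(\alpha,\beta)e(\Tr(\theta\alpha\beta))\,d\alpha\,d\beta=0\qquad(\theta\in K_\infty).
\end{equation}

Let a star denote the dual lattice for the trace form. Put $\cM=\fa\oplus\fb^*$, viewed as a lattice of row vectors, and $G=\mathrm{SL}_2(K_\infty)$. Let $\Gamma$ be the stabiliser of $\cM$ in $\mathrm{SL}_2(K)$. It is one of finitely many congruence lattices. Give $Y=\Gamma\backslash G$ its invariant probability measure. Define
$$\psi(\alpha,\gamma)=\int_{K_\infty}W(\alpha,\beta)e(\Tr(\beta\gamma))\,d\beta,\qquad\cE(\Gamma g)=\sum_{v\in\cM}\psi(vg),$$
$$n(\theta)=\begin{pmatrix}1&\theta\\0&1\end{pmatrix},\qquad a=\begin{pmatrix}A^{-1}&0\\0&A\end{pmatrix}.$$
Poisson summation in $\beta$ gives, with a constant $c_\fb>0$,
\begin{equation}\label{poisson}
\sum_{\alpha\in\fa,\,\beta\in\fb}W(\alpha/A,\beta/A)e(\Tr(\theta\alpha\beta))=c_\fb A^2\cE(\Gamma n(\theta)a).
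\end{equation}
Write $\ell_i(\lambda z)=\Tr(\lambda_iz)$. Since $\lambda\fa\fb\subseteq\cO$, the $\lambda_i$ are linearly independent elements of $(\fa\fb)^*$, and $1\ll|\lambda_i|\ll X^\eta$. With $y(\xi)=\Gamma n(\xi_1\lambda_1+\xi_2\lambda_2)a$, we obtain
\begin{equation}\label{fourier}
S=c_\fb A^2\int_{[0,1]^2}\cE(y(\xi))\hat f_1(\xi_1)\hat f_2(\xi_2)\,d\xi .
\end{equation}

For a function $\Psi$ on $Y$, let $\|\Psi\|_{(l)}$ be the largest supremum of its Lie derivatives of order at most $l$. This norm is submultiplicative up to a constant, and right translation by $g$ multiplies it by $O(\|g\|^{2l})$.

\begin{lem}\label{bounded}
For each $l$ we have $\|\cE\|_{(l)}\ll X^{C\eta}$, with $C$ depending only on $l$.
\end{lem}

\begin{proof}
Each fixed Schwartz seminorm of $\psi$ is $O(X^{C\eta})$. By \eqref{zero}, $\int_{K_\infty}\psi(tv)\,dt=0$ for $v=(1,\theta)$. By scaling and continuity the same holds for all $v\in(1,0)G$. This property is invariant under $G$, so it passes to the Lie derivatives of $\psi$. It therefore suffices to bound $|\cE|$ by a fixed seminorm of $\psi$.

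The lattice $\cM g\subset\R^4$ has fixed covolume and is an $\cO$-module. Multiplying by a generator of the ring $\cO$ shows that its successive minima satisfy $m_1\asymp m_2$ and $m_3\asymp m_4$. Hence $m_1\ll1\ll m_3$. Let $v$ be a shortest nonzero vector, and let $\Pi=K_\infty v$. Lattice vectors outside $\Pi$ have length $\gg m_3$, and for $t\gg m_3$ there are $O(t^4)$ lattice vectors of length at most $t$. So these vectors make a bounded contribution. On the planar lattice $\cM g\cap\Pi$, both of whose minima are $\asymp m_1$, we use Poisson summation. The zero frequency vanishes, because $v\in(1,0)G$. The dual lattice has minima $\asymp1/m_1$, so the other frequencies contribute $O(m_1^{-2}\cdot m_1^3)$ times a seminorm.
\end{proof}

\subsection{Mixing}
We use the standard decay of matrix coefficients for congruence subgroups of $\mathrm{SL}_2(K)$. It follows from the spectral gap of Gelbart and Jacquet \cite{GJ}; see \cite[\S3]{KM} and \cite[\S9]{V}. There are $l$ and $\kappa\in(0,\frac12)$, depending only on $K$, such that
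\begin{equation}\label{mix}
\int_Y\Psi_1(yg)\Psi_2(y)\,dy=\int_Y\Psi_1\int_Y\Psi_2+O\big(\|g\|^{-\kappa}\|\Psi_1\|_{(l)}\|\Psi_2\|_{(l)}\big).
\end{equation}
After decreasing $\kappa$, this implies
\begin{equation}\label{horo}
\int_{[0,1]^2}\Psi(y(\xi))\,d\xi=\int_Y\Psi+O(A^{-\kappa}\|\Psi\|_{(l)}).
\end{equation}
Indeed, whatever the $\lambda_i$, the left side is the mean of $\Psi$ over the translate by $a$ of the fixed compact orbit $\Gamma n(K_\infty)\cong K_\infty/(\fa\fb)^*$. Thicken this orbit by lower triangular matrices $b$ within $\epsilon$ of the identity. This gives a smooth density of norm $O(\epsilon^{-C})$. Since $a^{-1}ba$ is within $O(\epsilon)$ of the identity, the mean changes by $O(\epsilon\|\Psi\|_{(1)})$. Now apply \eqref{mix} and optimise $\epsilon$.

The left side of \eqref{poisson} has mean zero in $\theta$, for every value of $A$. Letting $A\to\infty$ in \eqref{horo} with $W$ fixed, we deduce that $\int_Y\cE=0$.

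Let $1\le H_1\le H_2$. In \eqref{fourier} translate $\xi$ by $(s,t)/A^2$, and average over real $s\in[0,H_1]$ and $t\in[0,H_2]$. This replaces $y(\xi)$ by $y(\xi)n(s\lambda_1+t\lambda_2)$. Put
$$\Psi_{s,s'}(y)=\cE(yn(s\lambda_1))\overline{\cE(yn(s'\lambda_1))},\qquad
\mathcal B(y)=\E_{s,s'}\big|\E_t\Psi_{s,s'}(yn(t\lambda_2))\big|^2.$$
By Cauchy--Schwarz in $t$, and then in $(s,s')$, the averaged integrand is at most
$$\mathcal B(y(\xi))^{1/4}\big(\E_s|\hat f_1(\xi_1+s/A^2)|^2\big)^{1/2}\big(\E_t|\hat f_2(\xi_2+t/A^2)|^2\big)^{1/2}.$$
H\"older's inequality and Parseval's identity now give
$$S\ll X\|f_1\|_2\|f_2\|_2\Big(\int_{[0,1]^2}\mathcal B(y(\xi))\,d\xi\Big)^{1/4}.$$

We estimate the last integral in three steps, using Lemma \ref{bounded} each time. By \eqref{horo}, it equals $\int_Y\mathcal B+O(X^{C\eta}H_2^CA^{-\kappa})$. Opening the square and applying \eqref{mix} with $g=n((t-t')\lambda_2)$, we get
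$$\int_Y\mathcal B=\E_{s,s'}\Big|\int_Y\Psi_{s,s'}\Big|^2+O(X^{C\eta}H_1^CH_2^{-\kappa}).$$
Since $\cE$ has mean zero, \eqref{mix} with $g=n((s-s')\lambda_1)$ shows that the first term is $O(X^{C\eta}H_1^{-\kappa})$.

Here $C\ge1$ is independent of $\eta$. Take $H_2=A^{\kappa/(2C)}$ and $H_1=H_2^{\kappa/(2C)}$, and then take $\eta$ small enough. This gives $S\ll X^{1-2\delta}\|f_1\|_2\|f_2\|_2$. Summing over the $O(\cL)$ choices of $\fa,\fb,\lambda$ proves Theorem~\ref{t4}.

\section{Proof of Theorem \ref{t3}}

Take $\eta$ from Theorem \ref{t4}. We first show that there is $\delta_1>0$ such that
\begin{equation}\label{large}
\sum_zw(z)D_\bu(z\fc^{-1})\ll X^{2-\delta_1},
\end{equation}
uniformly in $\fc$, whenever all coordinates of $\bu\in\R^j$ exceed $(1-\eta)\cL$. For $j\ge3$ the sum is empty. For $j=0$, where $D_\bu$ is the indicator of the unit ideal, it has $O(\cL)$ terms.

For $j=1$, use \eqref{param} and take $(\ell_1(z),\ell_2(z))\in\Z^2$ as coordinates. The lattice condition $z\in\fc$ and the weight $V_\fa(e^{-u_1/2}z/\lambda)$ are superpositions of additive characters of total mass $O(1)$. So the sum is $O(\cL\|\hat f_1\|_\infty\|\hat f_2\|_\infty)$. This suffices, since $\|\hat f_i\|_\infty\ll XU_2(f_i;X)^{1/4}$.

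For $j=2$, Theorem \ref{t4} lets us replace $\bu$ by the vector $\bu'$ with the same sum and with $u_1'=(1-\eta)\cL$. Lemma \ref{typeII} then applies with $A=X^{1-\eta}$, the ideal $\fc$ being absorbed into $b$. This proves \eqref{large}.

Now put $\eta'=\delta_1/(2m)$ and use \eqref{Du}. The relevant $\bu\in\R^m$ have measure $O(\cL^m)$. If some $u_i$ lies in $[\eta'\cL,(1-\eta)\cL]$, Lemma \ref{typeII} saves a power of $X$. Otherwise, fix the factors $\fn_i$ with $u_i<\eta'\cL$ and absorb them into $\fc$. There are $O(X^{\delta_1/2})$ choices, and \eqref{large} applies to each. This proves Theorem \ref{t3}.

\section{Proof of Theorems \ref{t1} and \ref{t2}}

Let $\rho$ be a large power of $2$. Put $R=e^\rho$ and $\rho_0=(8mk+6)\rho$, and suppose that
\begin{equation}\label{range}
C_0\rho\le\cL\le4C_0\rho,
\end{equation}
where $C_0$ is large in terms of $k$ and $m$. We use a parameter $E\le R$. For Theorem \ref{t1} it will be a small fixed power of $R$, and for Theorem \ref{t2} a large fixed power of $\rho$.

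\subsection{Separating the factors}
Write $Q=ax_1^2+bx_1x_2+cx_2^2$, and put
$$z(\x)=ax_1+\tfrac12\big(b+\sqrt{b^2-4ac}\big)x_2\in\cO,$$
so that $Nz(\x)=aQ(\x)$. Let $q_0$ be the index of $z(\Z^2)$ in $\cO$, and define $\ell_i$ by $\ell_i(z(\x))=q_0L_i(\x)$.

Consider the monoid of tuples $\bn=(\fn_0,n_1,\dots,n_k)$, with $\|\bn\|=N\fn_0\,n_1\cdots n_k$. Its divisor function $\tau_m$ is the product of those of the components. Define $h$ by
$$(h*\tau_m)(\bn)=g\big(\|\bn\|/(\|\bn\|,a)\big).$$
Then $h$ is multiplicative over the rational primes, and $|h(\be)|\le\tau(\|\be\|)^C$. By (H4), $h(\be)=0$ if a prime $p\nmid a$ divides $\|\be\|$ exactly once. With $\bn(\x)=(z(\x)\cO,L_1(\x),\dots,L_k(\x))$ we have $g(F(\x))=(h*\tau_m)(\bn(\x))$. Put
$$S(\be)=\sum_{\x\in\Z^2\cap X\cR}\tau_m(z(\x)\fe_0^{-1})\prod_{i=1}^k\tau_m(L_i(\x)/e_i).$$
We claim that
\begin{equation}\label{trunc}
T_g(X)=\sum_{\|\be\|\le E}h(\be)S(\be)+O(X^2\cL^CE^{-\delta}).
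\end{equation}

Let $s(n)$ be the squarefull part of $n$. The omitted terms only involve points with $s(F(\x))\gg E$. A large prime dividing two of the factors of $F(\x)$ divides $(x_1,x_2)$. Hence
$$s(F(\x))\ll(x_1,x_2)^{k+1}s(Q(\x))\prod_is(L_i(\x)),$$
so $(x_1,x_2)$ or one of these squarefull parts is $\gg E^{1/(2k+2)}$. A linear form takes each value $O(X)$ times, and $Q$ takes the value $n$ at most $O(\tau(n)\cL)$ times. There are $O(t^{1/2})$ squarefull numbers up to $t$. Thus $O(X^2\cL^CE^{-2\delta})$ points are involved, and \eqref{trunc} follows by Cauchy--Schwarz.

\subsection{The linear factors}
Let $S'(\be)$ be $S(\be)$ with each $\tau_m(L_i(\x)/e_i)$ replaced by $\tau_{m,\rho}(L_i(\x)/e_i)$. Making the replacements one at a time, we write $S(\be)-S'(\be)$ as a sum of $k$ expressions
\begin{equation}\label{tele}
\sum_{z\in z(\Z^2\cap X\cR)}w(z)\tau_m(z\fe_0^{-1}).
\end{equation}
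By \eqref{major} and Lemma \ref{uniform}, each $w$ is admissible. This is uniform in $\be$, because replacing $f(n)$ by $f(n/q)$ does not change $U_s(f;X)$.

Multiplication by a character of $\cO$ preserves admissibility, since every character has the form $e(\xi_1\ell_1(z)+\xi_2\ell_2(z))$. So the condition $z\in z(\Z^2)$ can be removed at no cost. To remove the region, mollify $1_\cR$ at scale $1/\Theta$, where $1\le\Theta\le X$. This affects $O(X^2/\Theta)$ points, and so causes an error $O(X^2\cL^C\Theta^{-1/2})$. By Cauchy--Schwarz and Plancherel, the Fourier transform of the mollified function has $L^1$ norm $O(\Theta)$. If $k=2$, Theorem \ref{t3}, with $\Theta$ a small power of $X$, therefore gives
\begin{equation}\label{k2}
S(\be)-S'(\be)\ll X^{2-\delta}.
\end{equation}

For Theorem \ref{t2}, let $Z>|a|E$ be a large fixed power of $\cL$. Let $\cP$ be the set of prime ideals above the rational primes in $(Z,X^{1/4}]$, and let $\nu(\fn)$ be the number of $\fp\in\cP$ dividing $\fn$. Unless $\fp^2\mid\fn$ for some $\fp\in\cP$, we have Ramar\'e's identity
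$$\tau_m(\fn)1_{\nu(\fn)\ge1}=\sum_{\substack{\fp\fm=\fn\\\fp\in\cP}}\frac{m\,\tau_m(\fm)}{1+\nu(\fm)}.$$
Only $O(X^2/Z)$ nonzero $z$ with $|z|\ll X$ are divisible by such a square. A dyadic decomposition and Lemma \ref{typeII} thus give
$$\sum_{\nu(z\cO)\ge1}w(z)\tau_m(z\fe_0^{-1})\ll X^2\cL^CZ^{-1/5}.$$
Remove the lattice and the region as before, now with $\Theta=Z^{1/10}$. If $Z$ is large enough, the terms of \eqref{tele} with $\nu(z\cO)\ge1$ contribute $O(X^2)$ in total to \eqref{trunc}.

By \eqref{major}, the remaining terms contribute
\begin{equation}\label{flat}
\ll\sideset{}{^\flat}\sum_\x(|h|*\tau_m)(\bn(\x))\ll\sideset{}{^\flat}\sum_\x\tilde g(Q(\x))\prod_i\tilde g(L_i(\x)).
\end{equation}
Here $\flat$ means that $Q(\x)$ has no prime factor in $(Z,X^{1/4}]$, and $\tilde g$ is multiplicative with $\tilde g(p)=m$ and $\tilde g(p^j)=(j+1)^C$ for $j\ge2$. The second inequality holds because, for large $p$, the relation $p^2\mid F(\x)$ forces $p^2$ to divide one of the factors.

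We now use a special case of the upper bound of de la Bret\`eche and Tenenbaum \cite{BT}. Let $\chi$ be the quadratic character of $K$. Uniformly for multiplicative $g_i$ with $0\le g_i(p^j)\le(j+1)^C$,
$$\sum_{\x\in\Z^2\cap X\cR}g_0(Q(\x))\prod_{i=1}^kg_i(L_i(\x))\ll X^2\exp\sum_{p\le X}\frac{(1+\chi(p))(g_0(p)-1)+\sum_{i\ge1}(g_i(p)-1)}p .$$
It shows that \eqref{flat} is
\begin{equation}\label{sieve}
\ll X^2\cL^{k(m-1)-1}(\log Z)^m\ll X^2\cL^{r-m+\ve}.
\end{equation}

\subsection{The polynomial}
Let $0\le\psi_R\le1$ be an $R$-Lipschitz function on $\R^2$ that vanishes within distance $1/R$ of the complement of $\cR$, and equals $1$ at distance at least $2/R$ from it. Inserting $\psi_R(\x/X)$ into $S'(\be)$ costs $O(X^{2+\ve}/R)$. On the support of $\psi_R$ we have $L_i\gg R^{-1}$ and $Q\gg R^{-2}$, by (H3). So we may expand the linear factors by Lemma \ref{poly}.

This produces at most $R^{2mk}$ sums. Lemma \ref{Kmodel} applies to each, with $\rho_0$ in place of $\rho$, with $q\ll R^{2mk+1}$, and with $\Theta\ll RX^\ve$. We may therefore replace $\tau_m(z\fe_0^{-1})$ by $\tau_{m,\rho_0}(z\fe_0^{-1})$, with total error $O(X^{2+\ve}/R)$. Expand this function too, and replace each lattice sum by an integral. The error is $O(R^CX^{1+\ve})$ with $C=C(k,m)$, which is acceptable when $C_0$ is large.

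Let $\dens(\bd)$ be the density of the lattice $\{\x\in\Z^2:\bd\mid\bn(\x)\}$, and define
\begin{multline*}
P_\rho(t)=\sum_{\|\be\|\le E}h(\be)\sum_\bd\dens(\bd\be)\int\psi_R(\x)\,P_{\fd_0,\rho_0}\Big(2t+\log\frac{|a|Q(\x)}{N\fe_0}\Big)\\
\times\prod_{i=1}^kP_{d_i,\rho}\Big(t+\log\frac{L_i(\x)}{e_i}\Big)d\x .
\end{multline*}
This is a polynomial of degree at most $r$, independent of $X$. Note that $\sum_{\|\be\|\le E}|h(\be)|\ll E^2$. By \eqref{trunc}, \eqref{k2} and \eqref{sieve}, with $E$ chosen as announced, we have throughout the range \eqref{range}
\begin{equation}\label{almost}
X^{-2}T_g(X)=P_\rho(\cL)+\begin{cases}O(e^{-\delta\rho})&\text{for Theorem \ref{t1}},\\O(\rho^{r-m+\ve})&\text{for Theorem \ref{t2}}.\end{cases}
\end{equation}

The ranges for $\rho$ and $2\rho$ overlap in $[2C_0\rho,4C_0\rho]$. By interpolation, the coefficient of $t^j$ in $P_{2\rho}-P_\rho$ is at most a constant times $\rho^{-j}$ times the error in \eqref{almost}. In the first case all coefficients therefore converge exponentially fast as $\rho$ runs through the powers of $2$, and we let $P$ be the limit. In the second case, take $\ve<1$. The coefficients with $j>r-m$ converge with error $O(\rho^{r-m+\ve-j})$, and the others are themselves $O(\rho^{r-m+\ve-j})$. We then form $P$ from the limits with $j>r-m$. In both cases \eqref{almost} holds with $P$ in place of $P_\rho$, possibly with a smaller $\delta$.

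\subsection{The leading coefficient}
It remains to find the limit of $P_\rho(\cL)/\cL^r$. By M\"obius inversion write
$$\|\bd\|\dens(\bd\be)=\sum_{\br\mid\bd}\gamma(\be,\br),$$
where $\gamma$ is multiplicative over the rational primes. We always have $\dens(\bd)\ll\|\bd\|^{-1/(k+1)}$. For large $p$, we have $\dens(\bd)=1/p$ if $\|\bd\|=p$, and $\dens(\bd)\le p^{-2}$ if $p^2$ divides $\|\bd\|$. Hence, when $\|\be\br\|=p^j$,
$$\frac{h(\be)\gamma(\be,\br)}{\|\br\|}\ll j^C\min\big(p^{-2},p^{-j/(k+1)}\big),$$
the left side being zero when $j=1$ and $p$ is large. It follows that
$$\sum_{\be,\br}|h(\be)\gamma(\be,\br)|\,\frac{\tau_{m-1}(\br)}{\|\br\|}<\infty .$$
The sum over $\fr\mid\fd$ in Lemma \ref{poly} is always $O(\rho^{m-1}\tau_{m-1}(\fr)/N\fr)$. So that lemma and dominated convergence show that the limit is
$$\vol(\cR)\frac{(2L(1,\chi))^{m-1}}{(m-1)!^{\,k+1}}\sum_{\be,\br}h(\be)\gamma(\be,\br)\pi(\br),$$
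where $\pi(\br)$ is the product of $\pi$ over the components.

Put $\zeta_p=(1-1/p)^{-k-1}(1-\chi(p)/p)^{-1}$. On tuples whose norm is a power of $p$, the weights $\zeta_p^{1-m}\tau_{m-1}(\bd)/\|\bd\|$ form a probability measure, and $\pi(\br)$ is the probability that $\br\mid\bd$. The Euler factor at $p$ of the last sum is therefore
$$\zeta_p^{1-m}\sum_{\be,\bd}h(\be)\tau_{m-1}(\bd)\dens(\bd\be)=\zeta_p^{1-m}\int_{\Z_p^2}g\big(p^{v_p(F(\x))}\big)\,d\x,$$
the sum being over such tuples. The factors $(1-\chi(p)/p)^{m-1}$ cancel $L(1,\chi)^{m-1}$. Thus the product \eqref{const} converges and the limit is $C_g\vol(\cR)$. This completes the proof of Theorems \ref{t1} and~\ref{t2}.

\begin{thebibliography}{99}
\bibitem{AW} N. Achenjang and K. Woo, Prime values of linear forms and a quadratic form: one proof and two arithmetic applications. arXiv:2611.16062.
\bibitem{BB} R. de la Bret\`eche and T. D. Browning, Le probl\`eme des diviseurs pour des formes binaires de degr\'e 4. \emph{J. reine angew. Math.} \textbf{646} (2010), 1--44.
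\bibitem{BT} R. de la Bret\`eche and G. Tenenbaum, Moyennes de fonctions arithm\'etiques de formes binaires. \emph{Mathematika} \textbf{58} (2012), 290--304.
\bibitem{D} S. Daniel, On the divisor-sum problem for binary forms. \emph{J. reine angew. Math.} \textbf{507} (1999), 107--129.
\bibitem{FH} N. Frantzikinakis and B. Host, Higher order Fourier analysis of multiplicative functions and applications. \emph{J. Amer. Math. Soc.} \textbf{30} (2017), 67--157.
\bibitem{GJ} S. Gelbart and H. Jacquet, A relation between automorphic representations of GL(2) and GL(3). \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{11} (1978), 471--542.
\bibitem{GS} B. Green and M. Sawhney, Primes of the form $p^2+nq^2$. arXiv:2410.04189.
\bibitem{GSS} R. Guria, P. Sharma and S. Singh, On quadric surfaces weighted by arbitrary coefficients. arXiv:2610.12944.
\bibitem{KM} D. Y. Kleinbock and G. A. Margulis, Logarithm laws for flows on homogeneous spaces. \emph{Invent. Math.} \textbf{138} (1999), 451--494.
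\bibitem{KKL} N. Kravitz, B. Kuca and J. Leng, Quantitative concatenation for polynomial box norms. arXiv:2407.08636.
\bibitem{LP} W. H. Leung and M. Pandey, The divisor function along sums of two biquadrates. arXiv:2601.11392.
\bibitem{MSTT} K. Matom\"aki, X. Shao, T. Tao and J. Ter\"av\"ainen, Higher uniformity of arithmetic functions in short intervals I. All intervals. \emph{Forum Math. Pi} \textbf{11} (2023), e29.
\bibitem{M} L. Matthiesen, Correlations of the divisor function. \emph{Proc. London Math. Soc.} \textbf{104} (2012), 827--858.
\bibitem{PP} S. Peluse and S. Prendiville, Quantitative bounds in the nonlinear Roth theorem. \emph{Invent. Math.} \textbf{238} (2024), 865--903.
\bibitem{V} A. Venkatesh, Sparse equidistribution problems, period bounds and subconvexity. \emph{Ann. of Math.} \textbf{172} (2010), 989--1094.
\end{thebibliography}
\end{document}
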